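\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem*{problem*}{Problem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Frob}{Frob}
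\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\cores}{cores}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{[#1]}\par\nopagebreak\smallskip}

\begin{document}

\title[Mordell--Weil groups over locally algebraically closed fields]{On the Mordell--Weil groups of abelian varieties over locally algebraically closed Galois extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Abelian varieties, Selmer groups, Diophantine stability, PAC fields, Ample fields}

\begin{abstract}
Fix a number field $k$. We construct a prosolvable Galois extension $N/k$ which has no real place, whose Henselian closures are all algebraically closed, and over which the Mordell--Weil theorem holds up to twisting. That is, for every abelian variety over a finite extension $N'$ of $N$, some twist of some power has a finitely generated group of $N'$-points. In particular, no finite extension of $N$ is ample or pseudo algebraically closed. This solves a problem of Fried and Jarden within the class of Galois extensions of $\Q$. The proof uses Selmer groups over group rings, a Chevalley--Warning theorem, and a reciprocity law for higher differences of Selmer matrices.
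\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $k$ be a number field with algebraic closure $\overline{k}$. We write $G_F$ for the absolute Galois group of a field $F$. A Galois extension $N/k$ is said to be \emph{locally algebraically closed} at a place $v$ of $k$ if $Nk_v=\overline{k}_v$. This holds at every place exactly when $N$ is not formally real and the Henselian closure of $N$ at each non-trivial valuation is $\overline{k}$. Since local Galois groups are prosolvable, the maximal solvable extension $\Q_{\mathrm{solv}}$ of $\Q$ is an example.

A field is \emph{pseudo algebraically closed} (PAC) if every geometrically integral variety over it has a rational point. It is \emph{ample}, or large, if every smooth curve with one rational point has infinitely many. PAC fields are ample. By a theorem of Frey and Prestel \cite[Corollary 11.5.5]{FJ08}, the Henselian closures of a PAC field are separably closed. We study the converse for Galois extensions.

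\begin{question}\label{question}
Suppose that a Galois extension $N/k$ is locally algebraically closed at every place. Is $N$ a PAC field? Is at least some finite extension of $N$ ample?
\end{question}

The question lies between the two parts of the following problem. A positive answer to its first half would settle part (a), and a negative answer settles part (b).

\begin{problem*}[{\cite[Problem 11.5.9]{FJ08}}]\hfill
\begin{enumerate}
\item[(a)] Is $\Q_{\mathrm{solv}}$ a PAC field?
\item[(b)] Is there an infinite field of finite transcendence degree over its prime field, neither formally real nor PAC, all of whose Henselian closures are separably closed?
\end{enumerate}
\end{problem*}

Part (b) reappears as Problem 36.2.2(b) in the fourth edition of the same book, and it is left open in the recent preprint \cite{Sol}. Our main theorem answers both halves of Question~\ref{question} in the negative. By a twist of an abelian variety we mean an abelian variety over the same field which becomes isomorphic to it over the algebraic closure.

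\begin{theorem}[Main Theorem]\label{thm:main}
Let $k$ be a number field, and let $\Sigma_0$ be a finite, possibly empty, set of places of $k$. There is a Galois extension $N/k$ with prosolvable Galois group which satisfies the following conditions.
\begin{enumerate}
\item The places in $\Sigma_0$ split completely in $N$, and $N$ is locally algebraically closed at all other places.
\item For every finite extension $N'/N$ and every abelian variety $B/N'$, there are an integer $n\geq1$ and a twist $A/N'$ of $B^n$ such that $A(N')$ is finitely generated.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
There is a Galois extension $N\subset\Q_{\mathrm{solv}}$ of $\Q$ which is not formally real, whose Henselian closures are all algebraically closed, and none of whose finite extensions is ample or PAC.
\end{corollary}

\begin{proof}
Take $k=\Q$ and $\Sigma_0=\emptyset$. Let $N'/N$ be finite, and let $A/N'$ be a non-zero abelian variety with $A(N')$ finitely generated. There is a number field $k'\subset N'$ over which $A$ is defined and for which $A(N')=A(k')$. By Bertini's theorem, $A\times A$ contains a smooth geometrically connected curve $C/k'$ through the origin which is a complete intersection of very ample divisors. Its genus is at least $2$ by adjunction. Hence $C(N')=C(k')$ is non-empty and, by Faltings' theorem \cite{Fa83}, finite.
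\end{proof}

The field $N$ is a union of finite Galois extensions of $k$. To pass from one of them to the next, we use the following condition on abelian varieties.

\begin{definition}\label{def:condition}
Let $K/k$ be a finite Galois extension, and let $\ell$ be a prime. An abelian variety $A/k$ \emph{satisfies $(\mathrm{C}_\ell)$ over $K$} if the following two conditions hold.
\begin{enumerate}
\item Some $g_0\in G_{K(\mu_\ell)}$ fixes no non-zero point of $A[\ell]$.
\item $A$ is a product of abelian varieties $A_i/k$ with the following property. For each $i$, some $g_i\in G_{K(\mu_\ell)}$ acts on the Tate module $T_\ell A_i$ by an operator which commutes with $G_k$, has finite order prime to $\ell$, and has no eigenvalue $\pm1$.
\end{enumerate}
\end{definition}

We will see in Lemma~\ref{lem:twist} that every abelian variety has a twisted power satisfying $(\mathrm{C}_\ell)$ for all $\ell$ at once.

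\begin{theorem}\label{thm:step}
Let $K/k$ be a finite Galois extension, let $\ell$ be any prime, and suppose that $A/k$ satisfies $(\mathrm{C}_\ell)$ over $K$. Prescribe characters $\chi_u\colon G_{K_u}\to\F_\ell$ at the places $u$ in a finite set $\Sigma$ of places of $K$. Then there is a character $\chi\colon G_K\to\F_\ell$ with these local components such that the Galois closure $L$ over $k$ of the field cut out by $\chi$ satisfies
\[
A(L)=A(K).
\]
Moreover, we can take $L$ to be linearly disjoint over $K$ from $K(\mu_p,A[p^\infty])$ for every prime $p$.
\end{theorem}

\begin{remark}
We do not claim that $B(N')$ itself is finitely generated in Theorem~\ref{thm:main}. Condition $(\mathrm{C}_\ell)$ excludes self-dual constituents of the Tate module, for which root numbers can force Selmer ranks to grow. We also do not decide whether $\Q_{\mathrm{solv}}$ is PAC. Corollary~\ref{cor:main} shows that this cannot follow from its being Galois over $\Q$ and locally algebraically closed.
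\end{remark}

\section{Remarks and Outlines}

\subsection{Key Ingredients}

Put $\Gamma=\Gal(K/k)$. The field $L$ in Theorem~\ref{thm:step} is cut out by all the characters $a\chi$ with $a\in\F_\ell[\Gamma]$, so a single $\chi$ must make all the corresponding twists of $A$ have rank zero. This causes two difficulties. First, a place which ramifies in $L$ does so together with its conjugates, and the Chebotarev density theorem does not control the symbols between conjugate places (compare \cite{FIMR13}). Second, $a\chi$ may be invariant under a subgroup of $\Gamma$ of order divisible by $\ell$, so the relevant residual representations need not be semisimple. We therefore make no attempt to kill Selmer groups modulo $\ell$. We lower the $\ell$-adic Selmer ranks directly, using three ingredients.

\begin{enumerate}
\item \textbf{Selmer matrices over group rings}
\begin{itemize}
\item \textbf{Relevant results}: Proposition~\ref{prop:free}, Lemma~\ref{lem:difference}, Proposition~\ref{prop:semicontinuity}.
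\item \textbf{Role}: Selmer ranks are bounded in terms of a matrix which depends polynomially on the twisting character.
\end{itemize}
\item \textbf{A Chevalley--Warning theorem}
\begin{itemize}
\item \textbf{Relevant results}: Lemma~\ref{lem:CW}, Lemma~\ref{lem:shrink}.
\item \textbf{Role}: The terms of low degree, which include the symbols we cannot control, can be made to vanish.
\end{itemize}
\item \textbf{A reciprocity law for higher differences}
\begin{itemize}
\item \textbf{Relevant results}: Lemma~\ref{lem:two}, Proposition~\ref{prop:symbols}.
\item \textbf{Role}: Certain terms of high degree are governed by Frobenius elements, and iterated commutators make them non-zero.
\end{itemize}
\end{enumerate}

\subsection{Outline of the proof}

\begin{enumerate}
\item \textbf{Preliminaries}: Section~\ref{sec:prelim} recalls global duality, constructs characters ramified at two places, and proves the Chevalley--Warning theorem that we need.
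\item \textbf{Selmer matrices}: Section~\ref{sec:selmer} shows that a small perturbation of the Selmer matrix cannot raise the rank. If it preserves the rank, then one block of the matrix vanishes to nearly twice the precision of the perturbation.
\item \textbf{A character of minimal rank}: In Section~\ref{sec:variation} we choose $\chi$ to minimize the sum of all the relevant Selmer ranks. If this sum is positive, we construct a cube of small perturbations on which an entry of that block has a non-zero top difference. This contradiction proves Theorem~\ref{thm:step}.
\item \textbf{The tower}: Section~\ref{sec:tower} iterates Theorem~\ref{thm:step} to prove the main theorem.
\end{enumerate}

\subsection{Relevant works}

The results closest to Theorem~\ref{thm:main} are the following.
\begin{itemize}
\item Geyer and Jarden \cite{GJ01} construct non-PAC fields whose Henselian closures are separably closed. Their examples have infinite transcendence degree.
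\item The preprint \cite{Sol} shows that part (b) of the problem would follow from the existence of a minimal PAC field of positive characteristic which is not algebraic over a finite field.
\item Mazur and Rubin \cite{MR18} prove Diophantine stability for simple abelian varieties, with all endomorphisms defined over the base, in cyclic extensions of degree $\ell^n$ which split at prescribed places. Here $\ell$ ranges over a set of primes of positive density. In \cite{MR20} they construct non-ample algebraic fields whose degree over $\Q$ is divisible by every integer. Theorem~\ref{thm:main} makes the completions themselves as large as possible, and does so in a Galois extension.
\end{itemize}

The proof borrows several ideas.
\begin{itemize}
\item Ramifying at ``silent'' places, where local cohomology vanishes, is a device of Klagsbrun, Mazur, and Rubin \cite{KMR13,MR18}.
\item Making a Selmer group free over a group ring by relaxing it at auxiliary places goes back to Bertolini and Darmon \cite{BD94}; see also \cite{MR04}.
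\item Removing uncontrolled symbols by the Chevalley--Warning theorem is the idea behind Shafarevich's shrinking procedure \cite[Chapter IX, \S6]{NSW08}.
\item The principle that alternating sums over cubes of twists are governed by Frobenius elements is due to Smith \cite{Sm22}. Related variations of the Cassels--Tate pairing under a single twist appear in \cite{Sm16,Mo23}.
\end{itemize}

\section{Auxiliary characters and polynomial maps}\label{sec:prelim}

This section collects the general tools used later. The prime $\ell$ is fixed until Section~\ref{sec:tower}.

\subsection{Global duality}

Let $F$ be a number field, let $Y$ be a finite $G_F$-module, and let $Y^\vee=\Hom(Y,\overline{F}^\times)$. A Selmer structure $\mathcal{L}$ is a family of subgroups $\mathcal{L}_u\subset H^1(F_u,Y)$, almost all equal to the unramified subgroup. Denote by $H^1_{\mathcal{L}}(F,Y)$ its Selmer group, and by $\mathcal{L}^\perp$ the dual structure on $Y^\vee$.

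\begin{theorem}[{\cite[Theorem 8.7.9]{NSW08}, \cite[Theorem 2.3.4]{MR04}}]\label{thm:PT}\hfill
\begin{enumerate}
\item We have
\[
\frac{\#H^1_{\mathcal{L}}(F,Y)}{\#H^1_{\mathcal{L}^\perp}(F,Y^\vee)}
=\frac{\#H^0(F,Y)}{\#H^0(F,Y^\vee)}\prod_u\frac{\#\mathcal{L}_u}{\#H^0(F_u,Y)}.
\]
\item If $\mathcal{L}\subset\mathcal{L}'$, then the images of
\[
H^1_{\mathcal{L}'}(F,Y)\to\bigoplus_u\mathcal{L}'_u/\mathcal{L}_u
\quad\text{and}\quad
H^1_{\mathcal{L}^\perp}(F,Y^\vee)\to\bigoplus_u\mathcal{L}_u^\perp/\mathcal{L}_u'^{\perp}
\]
are exact annihilators under the sum of the local pairings.
\end{enumerate}
\end{theorem}

Let $K/k$ be a finite Galois extension with group $\Gamma$. This group acts on $\Hom(G_K,\F_\ell)$ by $(\gamma\varphi)(\sigma)=\varphi(\gamma^{-1}\sigma\gamma)$. Fix an isomorphism of groups $\rho\colon\mu_\ell\to\F_\ell$.

Let $w$ be a place of $\overline{k}$ above a finite place $v\nmid\ell$ which splits completely in $K(\mu_\ell)$. The restriction of a character $\varphi\colon G_K\to\F_\ell$ to the inertia group at $w$ is $c\rho$ composed with the tame character to $\mu_\ell$, for a unique $c\in\F_\ell$. We call $c$ the \emph{residue} of $\varphi$ at $w$. With the appropriate sign convention for local invariants,
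\begin{equation}\label{eq:tame}
\inv_w(\varphi\cup\beta)=c\,\rho(\beta(\Frob_w))
\end{equation}
for every unramified local class $\beta$ with values in $\mu_\ell$. For $\gamma\in G_k$, the residue of $\gamma\varphi$ at $\gamma w$ is $\omega(\gamma)^{-1}c$, where $\omega$ is the cyclotomic character modulo $\ell$.

\begin{lemma}\label{lem:two}
Let $S$ be a finite set of places of $k$ containing those above $\ell\infty$ and those ramified in $K$. There is a finite Galois extension $\Omega_S/k$, abelian over $K(\mu_\ell)$ and unramified outside $S$, with the following property.

Let $w,w'$ be places of $\overline{k}$ above distinct places of $k$ outside $S$. Suppose that their Frobenius elements agree on $\Omega_S$ and are trivial on $K(\mu_\ell)$. Then there is a character $\varphi\colon G_K\to\F_\ell$ which is locally trivial above $S$, is ramified only at the two places of $K$ below $w$ and $w'$, and has residue $1$ at $w$ and $-1$ at $w'$.
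\end{lemma}

\begin{proof}
The classes in $H^1(K,\mu_\ell)=K^\times/K^{\times\ell}$ unramified outside $S$ form a finite $\Gamma$-stable group $\mathcal{B}$. Put $\Omega_S=K(\mu_\ell,\mathcal{B}^{1/\ell})$. By Theorem~\ref{thm:PT}(2) and \eqref{eq:tame}, the character exists if $\beta(\Frob_w)=\beta(\Frob_{w'})$ for all $\beta\in\mathcal{B}$. This holds because the restriction of $\beta$ to $G_{K(\mu_\ell)}$ factors through $\Gal(\Omega_S/K(\mu_\ell))$.
\end{proof}

\subsection{A Chevalley--Warning theorem}

Let $H$ be an $\F_\ell$-vector space, and let $P$ be a finite abelian $\ell$-group. For $f\colon H\to P$, put $(\nabla_\varphi f)(\psi)=f(\psi+\varphi)-f(\psi)$. We say that $f$ has \emph{degree at most $d$} if all its $(d+1)$-fold differences vanish. Given $\varphi_1,\dots,\varphi_n\in H$ and $X\in\{0,1\}^n$, we then have
\begin{equation}\label{eq:newton}
f\Big(\sum_j X_j\varphi_j\Big)=\sum_{\#J\leq d}\Big(\Big(\prod_{j\in J}\nabla_{\varphi_j}\Big)f\Big)(0)\prod_{j\in J}X_j .
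\end{equation}
In particular, if $f$ vanishes on all subsums of the $\varphi_j$ with at most $d$ terms, then it vanishes on all subsums. The next lemma is a form of Schanuel's theorem \cite{Sc74}.

\begin{lemma}\label{lem:CW}
There is a constant $C(P,d)$ with the following property. Let $f_1,\dots,f_q\colon H\to P$ have degree at most $d$ and vanish at $0$. If $n>C(P,d)\,q$ and $\varphi_1,\dots,\varphi_n\in H$, then there is a non-empty set $J\subset\{1,\dots,n\}$ such that $f_i(\sum_{j\in J}\varphi_j)=0$ for all $i$.
\end{lemma}

\begin{proof}
We may assume that $P=\Z/\ell^b\Z$. By \eqref{eq:newton}, each $f_i$ is given on $\{0,1\}^n$ by a polynomial $F_i\in\Z[X_1,\dots,X_n]$ of degree at most $d$. Put $Q=\prod_i\binom{F_i-1}{\ell^b-1}$. By Lucas' theorem, the integer $Q(X)$ is prime to $\ell$ exactly when $\ell^b$ divides every $F_i(X)$. If $n>d\ell^bq$, then $\deg Q<n$, so the alternating sum of $Q$ over $\{0,1\}^n$ is zero. Since $Q(0)$ is prime to $\ell$, so is $Q(X)$ for some $X\neq0$.
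\end{proof}

\section{Selmer matrices}\label{sec:selmer}

In this section we describe the Selmer groups in a family of twists by a single square matrix over a group ring.

Let $E/\Q_\ell$ be a finite extension containing a primitive $\ell$-th root of unity $\zeta$. Denote by $\Oh$ its ring of integers, by $\varpi$ a uniformizer, and by $\F$ its residue field. Put $\pi=\zeta-1$. The twist of a Galois module $Y$ over $\Oh$ by $\zeta^\psi$, for an $\F_\ell$-valued character $\psi$, is written $Y(\psi)$. An element of a profinite group is \emph{$\ell$-regular} if its image in every finite quotient has order prime to $\ell$.

Throughout the section we fix the following data.
\begin{itemize}
\item A number field $F$, and a non-zero direct summand $U$ of the $G_F$-module $V_\ell A'\otimes_{\Q_\ell}E$, for some abelian variety $A'/F$.
\item A $G_F$-stable lattice $T\subset U$. We put $M=T/\varpi T$ and $M^*=\Hom_\F(M,\F)\otimes\mu_\ell\cong M^\vee$.
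\item An $\ell$-regular element $g\in G_{F(\mu_\ell)}$ which acts on $U$ as a scalar $\xi$ with $\xi^2\not\equiv1\pmod\varpi$.
\item A finite set $S_F$ of places of $F$ containing those above $\ell\infty$ and those where $U$ ramifies.
\end{itemize}

\subsection{Local conditions and cocycles}

We write $H^1_f$ for the Bloch--Kato subgroups \cite{BK90}. For $V_\ell A'$ the local ones are the images of the Kummer maps. For a lattice, $H^1_f$ is the preimage of the corresponding rational subspace. We have $H^0(F_u,U)=0$ for finite $u$, and $H^1(F_u,U)=0$ for $u\nmid\ell$. The same holds for the tensor product of $U$ with any representation of finite image, as one sees by passing to a Weil restriction.

\begin{lemma}\label{lem:euler}
We have $\sum_{u\mid\ell}\dim H^1_f(F_u,U)=\sum_{u\mid\infty}\dim H^0(F_u,U)$.
\end{lemma}

\begin{proof}
Put $\mathcal{E}=\End_F(A')\otimes\Q$ and $H=\bigoplus_{u\mid\infty}H_1(A'(\overline{F}_u),\Q)^{G_{F_u}}$. Then $H\otimes\mathbb{R}\cong\Lie(A')\otimes_\Q\mathbb{R}$ compatibly with $\mathcal{E}$, so $H\cong\Lie(A')$ as $\mathcal{E}$-modules. Furthermore,
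\[
\bigoplus_{u\mid\ell}H^1_f(F_u,V_\ell A')\cong\Lie(A')\otimes_\Q\Q_\ell,
\qquad
\bigoplus_{u\mid\infty}H^0(F_u,V_\ell A')\cong H\otimes\Q_\ell .
\]
By \cite{Fa83}, $U$ is the image of an idempotent of $\mathcal{E}\otimes E$. Applying this idempotent gives the result.
\end{proof}

\begin{lemma}\label{lem:normal}
Let $Y$ be a $G_F$-module over $\Oh$ on which $g$ acts as $\xi$ or as $\xi^{-1}$.
\begin{enumerate}
\item We have $H^0(F,Y)=0$. Each class in $H^1(F,Y)$ contains a unique cocycle $c$ with $c(g)=0$, which we call \emph{normalized}. In particular, $H^1(F,-)$ is left exact on such modules.
\item Suppose that $Y$ is finite, that an open normal subgroup $\Delta\subset G_F$ acts trivially on $Y$, and that $g$ is central in $G_F/\Delta$. If $c$ is a normalized cocycle, then $c(\Delta)$ and $c(G_F)$ generate the same $\Oh$-module.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds because $g-1$ is invertible on $Y$. For part (2), the submodule generated by $c(\Delta)$ is $G_F$-stable. Modulo this submodule, $c$ factors through $G_F/\Delta$, and so $gc(\sigma)=c(g\sigma)=c(\sigma g)=c(\sigma)$. Hence $c(\sigma)=0$ in the quotient.
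\end{proof}

\subsection{Selmer groups over group rings}

Let $r=\dim H^1_f(F,U)$. Let $\Sel(U/T)\subset H^1(F,U/T)$ consist of the classes which lie in the image of $H^1_f(F_u,U)$ at every place $u$. It is the direct sum of $(E/\Oh)^r$ and a finite module. Choose $e\geq0$ such that $\pi^e$ kills this finite module, and fix an integer $\nu>e$.

Only finitely many classes in $H^1(F,M^*)$ are unramified outside $S_F$. By Lemma~\ref{lem:normal}(2), the non-zero ones remain non-zero over $F(T/\pi^{2\nu}T,\mu_{\ell^{2\nu}})$. The Chebotarev density theorem therefore gives a finite set $Z$ of places outside $S_F$, split completely in that field, such that none of these non-zero classes is locally trivial at all places of $Z$. The $\Oh/\pi^{2\nu}$-module
\[
Q=\bigoplus_{u\in Z}H^1(F_u,T/\pi^{2\nu}T)/H^1_{\mathrm{ur}}(F_u,T/\pi^{2\nu}T)
\]
is free of rank $t=\#Z\cdot\dim U$.

\begin{definition}\label{def:selmer}
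We use the following notation.
\begin{itemize}
\item A place $u\notin S_F$ is \emph{silent} if $\Frob_u$ has no non-zero fixed vector on $M$ or on $M^*$.
\item $\cX$ is the group of characters $G_F\to\F_\ell$ which are locally trivial on $S_F\cup Z$ and ramified only at silent places.
\item A quotient $G$ of $G_F$ is \emph{admissible} if it is cut out by a finite subgroup of $\cX$. An element of $G_F$ acts on $\Oh[G]$ as multiplication by its image in $G$.
\item A \emph{coefficient ring} is a ring $\Lambda=(\Oh/b)[G]$, where $G$ is admissible and $\varpi\mid b\mid\pi^{2\nu}$. It is local and self-injective. We put $T_\Lambda=T\otimes_\Oh\Lambda$.
\item $\mathcal{L}_u(\Lambda)$ is the image of $H^1_f(F_u,T\otimes\Oh[G])$ in $H^1(F_u,T_\Lambda)$.
\item $\cS(\Lambda)$ is the group of classes in $H^1(F,T_\Lambda)$ which lie in $\mathcal{L}_u(\Lambda)$ for all $u\notin Z$. Localization at $Z$ gives a map $\partial\colon\cS(\Lambda)\to Q\otimes_\Oh\Lambda$.
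\end{itemize}
\end{definition}

The module $T_\Lambda$ is a successive extension of copies of $M$. At a silent place, local duality and the local Euler characteristic formula therefore show that all cohomology of $T_\Lambda$ and of $T_\Lambda^\vee$ vanishes. At the other places outside $S_F$, the module $T_\Lambda$ is unramified and $\mathcal{L}_u(\Lambda)$ is the unramified subgroup. At $u\in S_F$ we have $\mathcal{L}_u(\Lambda)=\mathcal{L}_u(\Oh/b)\otimes\Oh[G]$. Finally, by \cite[Lemma 1.3.8]{Ru00},
\begin{equation}\label{eq:cartesian}
\mathcal{L}_u(\Oh/b)=\ker\Big(H^1(F_u,T/bT)\to H^1(F_u,U/T)\big/\mathrm{im}\,H^1_f(F_u,U)\Big),
\end{equation}
where $T/bT$ is identified with the $b$-torsion of $U/T$.

\begin{proposition}\label{prop:free}
The $\Lambda$-module $\cS(\Lambda)$ is free of rank $t$. Each natural surjection $\Lambda\to\Lambda'$ of coefficient rings induces a surjection $\cS(\Lambda)\to\cS(\Lambda')$.
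\end{proposition}

\begin{proof}
By Lemma~\ref{lem:normal}(1), an element of the socle of the dual Selmer group comes from a class in $H^1(F,M^*)$. This class is unramified outside $S_F$, by the description of the local conditions above. It is locally trivial on $Z$, because the decomposition groups there act trivially on $T_\Lambda^\vee$. By the choice of $Z$ it is zero, so the dual Selmer group vanishes.

Put $T'=T\otimes\Oh[G]$. Since $H^1(F_u,T')/H^1_f(F_u,T')$ is torsion free, the long exact sequence for multiplication by $b$ gives
\[
\frac{\#\mathcal{L}_u(\Lambda)}{\#H^0(F_u,T_\Lambda)}
=\#(\Oh/b)^{\operatorname{rank}H^1_f(F_u,T')-\operatorname{rank}H^0(F_u,T')}.
\]
The product of these ratios over all $u$ is $1$, by Lemma~\ref{lem:euler} and because the places in $S_F$ split in the field cut out by $G$. Relaxing the conditions on $Z$ multiplies the product by $\#\Lambda^t$. Theorem~\ref{thm:PT}(1) now gives $\#\cS(\Lambda)=\#\Lambda^t$.

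By Lemma~\ref{lem:normal}(1) and \eqref{eq:cartesian}, the socle of $\cS(\Lambda)$ embeds in $\cS(\F)$, which has dimension $t$. Since $\Lambda$ is self-injective, $\cS(\Lambda)$ embeds in $\Lambda^t$. The embedding is an isomorphism by counting.

For the last claim, there is $\lambda\in\Lambda$, namely a power of $\varpi$ times a norm element, such that multiplication by $\lambda$ factors as $\Lambda\twoheadrightarrow\Lambda'\hookrightarrow\Lambda$. The image of $\cS(\Lambda)$ in $\cS(\Lambda')$ thus has at least $\#(\lambda\Lambda)^t=\#\cS(\Lambda')$ elements.
\end{proof}

By Lemma~\ref{lem:normal}(1) and \eqref{eq:cartesian}, the kernel of $\partial$ on $\cS(\Oh/\pi^{2\nu})$ is $\Sel(U/T)[\pi^{2\nu}]$. We may therefore choose bases of $\cS(\Oh/\pi^{2\nu})$ and $Q$ in which $\partial$ has matrix
\begin{equation}\label{eq:smith}
\begin{pmatrix}0_r&0\\0&D_0\end{pmatrix},
\end{equation}
where $D_0$ is diagonal with diagonal entries dividing $\pi^e$. Since $\cX$ is countable, Proposition~\ref{prop:free} allows us to lift the first basis to a compatible system of bases of all the $\cS(\Lambda)$. We fix such a system.

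\begin{definition}\label{def:matrix}
For admissible $G$, let $\Phi_G=\sum_{h\in G}\Phi_{G,h}\,h$ be the $t\times t$ matrix of $\partial$ over $(\Oh/\pi^{2\nu})[G]$. For $\psi,\psi_1,\dots,\psi_j\in\cX$, put
\[
\Phi(\psi)=\sum_{h\in G}\Phi_{G,h}\,\zeta^{\psi(h)},
\qquad
D(\psi_1,\dots,\psi_j)=\sum_{h\in G}\Phi_{G,h}\,\psi_1(h)\cdots\psi_j(h)\bmod\varpi .
\]
Here $G$ is any admissible quotient through which the characters factor. The result does not depend on $G$. The map $D$ is multilinear, and $\Phi(0)$ is the matrix \eqref{eq:smith}.
\end{definition}

\begin{lemma}\label{lem:difference}
For $1\leq j<2\nu$ and all $\psi\in\cX$, we have
\[
(\nabla_{\psi_1}\cdots\nabla_{\psi_j}\Phi)(\psi)\equiv\pi^jD(\psi_1,\dots,\psi_j)\pmod{\varpi\pi^j}.
\]
In particular, the map $\Phi\bmod\pi^\nu$ has degree at most $\nu-1$.
\end{lemma}

\begin{proof}
The left side is $\sum_h\Phi_{G,h}\zeta^{\psi(h)}\prod_i(\zeta^{\psi_i(h)}-1)$, and $\zeta^c-1\equiv c\pi\pmod{\pi^2}$.
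\end{proof}

\begin{proposition}\label{prop:semicontinuity}
Suppose that $\psi\in\cX$ satisfies $\Phi(\psi)\equiv\Phi(0)\pmod{\pi^\nu}$. Then $\dim H^1_f(F,U(\psi))\leq r$. If equality holds, then the upper left $r\times r$ block of $\Phi(\psi)$ is divisible by $\pi^{2\nu-e}$.
\end{proposition}

\begin{proof}
Let $r'=\dim H^1_f(F,U(\psi))$. Choose an admissible $G$ through which $\psi$ factors, and put $\Lambda=(\Oh/\pi^{2\nu})[G]$. Tensoring with $\epsilon_\psi=\sum_h\zeta^{-\psi(h)}h$ gives a $G_F$-map $T(\psi)\to T\otimes\Oh[G]$ which is injective modulo $\pi^{2\nu}$. The module $H^1_f(F,T(\psi))$ is free of rank $r'$ and saturated in $H^1(F,T(\psi))$. By Lemma~\ref{lem:normal}(1), its image in $\cS(\Lambda)=\Lambda^t$ is a free $\Oh/\pi^{2\nu}$-module of rank $r'$.

This image lies in $\ker\partial$. Each $h\in G$ acts on it by $\zeta^{\psi(h)}$, so it is contained in $\epsilon_\psi(\Oh/\pi^{2\nu})^t$, where $\partial$ acts through $\Phi(\psi)$. Hence $\ker\Phi(\psi)$ contains a free $\Oh/\pi^{2\nu}$-module of rank $r'$.

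Lift $\Phi(\psi)$ to a matrix over $\Oh$ with blocks $\Phi_{ij}$, $0\leq i,j\leq1$, as in \eqref{eq:smith}. The blocks $\Phi_{01}$ and $\Phi_{10}$ are divisible by $\pi^\nu$, and $\pi^e\Phi_{11}^{-1}$ is integral because $\nu>e$. Integral row and column operations therefore bring the matrix to block diagonal form, with blocks
\[
\Phi_{00}-\Phi_{01}\Phi_{11}^{-1}\Phi_{10}\quad\text{and}\quad\Phi_{11}.
\]
The kernel of $\Phi_{11}$ modulo $\pi^{2\nu}$ is killed by $\pi^e$. So the free module of rank $r'$ projects injectively to the kernel of the first block, and $r'\leq r$. If $r'=r$, then the first block vanishes modulo $\pi^{2\nu}$, and so $\pi^{2\nu-e}$ divides $\Phi_{00}$.
\end{proof}

\section{Variation of Selmer ranks}\label{sec:variation}

This section proves Theorem~\ref{thm:step}. We keep its notation and put $\Gamma=\Gal(K/k)$. The main step is the following statement, in which $E/\Q_\ell$ is any sufficiently large finite extension.

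\begin{proposition}\label{prop:vanishing}
There is a character $\chi\colon G_K\to\F_\ell$ with the prescribed components on $\Sigma$ such that $H^1_f(K,(V_\ell A\otimes E)(a\chi))=0$ for every non-zero $a\in\F_\ell[\Gamma]$.
\end{proposition}

\subsection{A character of minimal rank}\label{subsec:minimal}

For non-zero $a\in\F_\ell[\Gamma]$, let $\Gamma_a=\{\gamma\in\Gamma:\gamma a=a\}$ and $F_a=K^{\Gamma_a}$. Choose $b_a\in\F_\ell[\Gamma]$ with $a=\sum_{\gamma\in\Gamma_a}\gamma b_a$. For $\chi\colon G_K\to\F_\ell$, put
\[
\chi^{[a]}=\cores_{K/F_a}(b_a\chi)\in\Hom(G_{F_a},\F_\ell).
\]
This character is linear in $\chi$, and its restriction to $G_K$ is $a\chi$.

By \cite{Fa83}, the $G_{F_a}$-modules $V_\ell A_i\otimes E[\Gamma_a]$ are semisimple. We take $E$ so large that they are sums of absolutely irreducible modules, and fix such decompositions. Let $\mathcal{P}$ be the finite set of pairs $(a,W)$, where $a\neq0$ and $W$ is one of the summands belonging to $a$. Define
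\[
\mathrm{rk}(\chi)=\sum_{(a,W)\in\mathcal{P}}\dim H^1_f\big(F_a,W(\chi^{[a]})\big).
\]
By Shapiro's lemma, $\mathrm{rk}(\chi)=\sum_{a\neq0}\dim H^1_f(K,(V_\ell A\otimes E)(a\chi))$.

Characters with the prescribed components on $\Sigma$ exist by the Grunwald--Wang theorem, since $\ell$ is prime. Among them, we choose $\chi$ with $\mathrm{rk}(\chi)$ minimal. \emph{We assume that $\mathrm{rk}(\chi)>0$ and derive a contradiction.} We make the following choices, in this order.

\begin{enumerate}
\item Replace each $g_i$ in Definition~\ref{def:condition}(2) by its $\ell$-regular part. This does not change its action on $T_\ell A_i$. If $W$ comes from $A_i$, then by Schur's lemma $g_i$ acts on $W(\chi^{[a]})$ as a scalar $\xi$. It is a root of unity of order prime to $\ell$ other than $\pm1$, so $\xi^2\not\equiv1\pmod\varpi$. Every $G_k$-conjugate of $g_i$ acts as the same scalar.

\item Single out a pair $(a,W)$ with a non-zero class in $H^1_f(F_a,W(\chi^{[a]}))$, and let $x$ be the normalized cocycle in this class. The values of $x$ generate a non-zero bounded $G_{F_a}$-stable $\Oh$-module $T$, which is a lattice by irreducibility. We use this lattice for the distinguished pair, and arbitrary stable lattices for the other pairs.

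\item Choose $e$ as in Section~\ref{sec:selmer}, valid for all pairs, and put $\nu=e+\ell+\#\Gamma$.

\item Let $S_1$ be a finite set of places of $k$ containing those above $\ell\infty$, those below $\Sigma$, those of bad reduction for $A$, and those above which $K$ or $\chi$ ramifies. Apply Section~\ref{sec:selmer} to each $W(\chi^{[a]})$, with $S_F$ the set of places above $S_1$. Let $S\supset S_1$ be a finite set which also contains the places below all the resulting sets $Z$.
\end{enumerate}

From now on the symbols $a,F,U,T,M,g,\xi,r,Z,\Phi,D$, when used without further qualification, refer to the distinguished pair.

\begin{definition}
A place $v\notin S$ of $k$ is \emph{auxiliary} if its Frobenius class in $\Gal(K(\mu_\ell,A[\ell])/k)$ contains $g_0$. Let $\cH$ be the group of characters $G_K\to\F_\ell$ which are locally trivial above $S$ and ramified only above auxiliary places. Let $\cI$ be the closed normal subgroup of $G_k$ generated by the inertia groups outside $S$.
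\end{definition}

An auxiliary place splits completely in $K(\mu_\ell)$, and its Frobenius elements do not have $1$ as an eigenvalue on $A[\ell]$. Hence, for every pair $(a',W')$, the places of $F_{a'}$ above it are silent. It follows that $\psi^{[a']}$ lies in the group $\cX$ of that pair whenever $\psi\in\cH$. We abbreviate $\Phi(\psi^{[a]})$ to $\Phi(\psi)$, and likewise for $D$. Let
\[
\Psi(\psi)=\Big(\Phi_{a',W'}(\psi^{[a']})-\Phi_{a',W'}(0)\bmod\pi^\nu\Big)_{(a',W')\in\mathcal{P}}
\]
collect the perturbations of the matrices of all pairs. By Lemma~\ref{lem:difference}, $\Psi$ is a map of degree at most $\nu-1$ from $\cH$ to a finite abelian $\ell$-group $P$.

The class of $x$ modulo $\pi^{2\nu}$ is a column vector in the kernel of \eqref{eq:smith}. Its coordinates after the first $r$ are thus divisible by $\varpi$. Let $\mathbf{x}$ be the vector obtained by replacing them with $0$, and let $\mathbf{z}$ be the row vector $(1,0,\dots,0)$.

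\begin{lemma}\label{lem:minimal}
If $\psi\in\cH$ and $\Psi(\psi)=0$, then $\mathbf{z}\,\Phi(\psi)\,\mathbf{x}\equiv0\pmod{\pi^{2\nu-e}}$.
\end{lemma}

\begin{proof}
The character $\chi+\psi$ has the prescribed components on $\Sigma$. By Proposition~\ref{prop:semicontinuity}, each term of $\mathrm{rk}(\chi+\psi)$ is at most the corresponding term of $\mathrm{rk}(\chi)$. By minimality, the terms are equal. The second part of that proposition now applies to the distinguished pair.
\end{proof}

\subsection{Removing the terms of low degree}

Fix $n\geq2(\nu+\ell)$ so large that
\begin{equation}\label{eq:n}
\binom{n}{\nu}>C(P,\nu-1)\sum_{j<\nu}\binom{n}{j}.
\end{equation}

\begin{lemma}\label{lem:shrink}
There are $\psi_1,\dots,\psi_n\in\cH$ with the following properties.
\begin{enumerate}
\item The characters $\gamma\psi_i$, for $\gamma\in\Gamma$ and $1\leq i\leq n$, are linearly independent on $\cI$.
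\item $\Psi(\psi_J)=0$ for every $J\subset\{1,\dots,n\}$, where $\psi_J=\sum_{j\in J}\psi_j$.
\item If $G'$ is the quotient of $G_F$ cut out by the $\psi_i^{[a]}$, then $\Phi_{G'}\equiv\Phi(0)\pmod\varpi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma~\ref{lem:two} and the Chebotarev density theorem give an infinite sequence in $\cH$, each member of which is ramified at exactly two places of $K$, with all these places lying above distinct places of $k$. We take each $\psi_i$ to be a non-empty sum of members not used before. Then $\psi_i$ is ramified at exactly one place above some place of $k$, above which the other $\psi_j$ are unramified. This gives (1).

Suppose that $\psi_1,\dots,\psi_{i-1}$ have been chosen. Consider the maps
\[
\psi\mapsto\Psi(\psi_J+\psi)
\quad\text{and}\quad
\psi\mapsto D(\psi_{i_1},\dots,\psi_{i_j},\psi,\dots,\psi),
\]
where $J\subset\{1,\dots,i-1\}$, all indices are less than $i$, and $D$ has at most $n(\ell-1)$ arguments, at least one of which is $\psi$. These are finitely many maps of bounded degree which vanish at $0$. By Lemma~\ref{lem:CW}, we can choose $\psi_i$ to be a common zero. This gives (2).

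It also shows that $\sum_h\Phi_{G',h}f(h)\equiv\Phi(0)f(1)\pmod\varpi$ whenever $f$ is a monomial of degree at most $n(\ell-1)$ in the $\psi_i^{[a]}$. These monomials span the functions $G'\to\F_\ell$, so (3) follows.
\end{proof}

\subsection{Prescribing the terms of high degree}

For $I\subset\{1,\dots,n\}$ and $\varphi\in\cH$, put
\[
\delta_I(\varphi)=\mathbf{z}\,D\big((\psi_i)_{i\in I},\varphi\big)\,\mathbf{x}\in\F .
\]
This is linear in $\varphi$.

\begin{proposition}\label{prop:symbols}
There is an integer $d$ with $\nu\leq d\leq\nu+\ell-2$ which has the following property. For each $I\subset\{1,\dots,n\}$ of size $d$, there is $\varphi_I\in\cH$ such that $\delta_I(\varphi_I)\neq0$ and $\delta_{I'}(\varphi_I)=0$ for every other $I'$ of size $d$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:shrink}(1), the characters $\psi_i^{[a]}$ are linearly independent. Write the dual basis of $G'$ as $1+y_1,\dots,1+y_n$. Then
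\[
R:=\F[G']=\F[y_1,\dots,y_n]/(y_1^\ell,\dots,y_n^\ell).
\]
Let $\fa$ be the maximal ideal of $R$, and put $y_I=\prod_{i\in I}y_i$. Let $M_R=M\otimes_\F R$ and $M_R^*=\Hom_R(M_R,R)\otimes\mu_\ell$. We have an equivariant $R$-bilinear pairing
\[
\langle\ ,\ \rangle\colon M_R\times M_R^*\to R\otimes\mu_\ell,
\]
where $G_F$ acts on the target only through $\mu_\ell$. We extend $\rho$ and the local invariants $R$-linearly. Composing with the trace to $\F_\ell$ of the coefficient of $1\in G'$ identifies $M_R^*$ with $M_R^\vee$. Under this identification, an $R$-submodule has the same annihilator for the $R$-valued local pairing as for Tate's pairing.

\step{Lifting two classes to $R$}

By Lemma~\ref{lem:shrink}(3), the matrix of $\partial$ over $R$ is $\Phi(0)\bmod\varpi$. So the class in $\cS(R)$ with coordinates $\mathbf{x}$ lies in $\mathcal{L}_u(R)$ at every place, including those of $Z$. Let $\tilde{x}$ be a cocycle in this class. Its reduction $\bar{x}$ modulo $\fa$ is cohomologous to $x\bmod\varpi$.

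By local duality, $\mathbf{z}$ defines an element of $\bigoplus_{u\in Z}H^1_{\mathrm{ur}}(F_u,M_R^*)$, and this element annihilates $\partial\cS(R)$. By Theorem~\ref{thm:PT}(2), it is the localization of a cocycle $\tilde{z}\colon G_F\to M_R^*$ whose class lies in $\mathcal{L}_u(R)^\perp$ at every place. The reduction $\bar{z}$ of $\tilde{z}$ modulo $\fa$ has non-zero class, because its localization at $Z$ is non-zero.

Let $\Delta$ be the largest normal subgroup of $G_k$ which lies in $G_{K(\mu_\ell)}$ and acts trivially on $M_R$. It is open. Every $G_k$-conjugate of $g$ is an $\ell$-regular element of $G_{K(\mu_\ell)}$ and acts on $M_R$ as $\xi$. Hence $g$ is central in $G_k/\Delta$. By Lemma~\ref{lem:normal}(2) and the choice of $T$, the set $\bar{x}(\Delta)$ spans $M$. By the same lemma, $\bar{z}(\Delta)\neq0$. So there are $s_0,s'\in\Delta$ with
\begin{equation}\label{eq:nonzero}
\langle\bar{x}(s_0),\bar{z}(s')\rangle\neq0 .
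\end{equation}

All local invariants of $\tilde{x}\cup\tilde{z}\in\mathrm{Br}(F)[\ell]\otimes R$ vanish. Hence $\tilde{x}\cup\tilde{z}=d\theta$ for a continuous cochain $\theta\colon G_F\to R\otimes\mu_\ell$. Explicitly,
\begin{equation}\label{eq:theta}
\theta(\sigma\tau)=\theta(\sigma)+\sigma\theta(\tau)-\langle\tilde{x}(\sigma),\sigma\tilde{z}(\tau)\rangle .
\end{equation}

\step{Two auxiliary places}

Choose a finite Galois extension $\Omega/k$ which contains $K(\mu_\ell,A[\ell])$ and the fixed field of $\Delta$, such that $\tilde{x}$, $\tilde{z}$, and $\theta$ factor through $\Gal(\Omega/F)$. Let $S'\supset S$ be a finite set containing the places ramified in $\Omega$.

Let $s\in\Delta\cap\cI$, and write $[s,s']=ss's^{-1}s'^{-1}$. By the Chebotarev density theorem, there are places $w,w'$ of $\overline{k}$, above distinct places $v,v'\notin S'$, such that
\[
\Frob_w=[s,s']\,g_0
\quad\text{and}\quad
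\Frob_{w'}=g_0
\qquad\text{in }\Gal(\Omega\Omega_{S'}/k).
\]
The commutator lies in $\cI$, so it acts trivially on $K(\mu_\ell,A[\ell])$. Thus $v$ and $v'$ are auxiliary. The commutator is also trivial on $\Omega_{S'}$, which is abelian over $K(\mu_\ell)$. Let $\varphi_0\in\cH$ be the character given by Lemma~\ref{lem:two} for $S'$, $w$, and $w'$.

Write $a=\sum_\gamma a_\gamma\gamma$, fix $\gamma_0\in\Gamma$ with $a_{\gamma_0}\neq0$, and put
\[
\varphi=\gamma_0^{-1}\varphi_0\in\cH,\qquad\phi=\varphi^{[a]}.
\]
Fix a set $\mathcal{R}\ni1$ of representatives for $G_F\backslash G_k$. The places of $F$ above $v$ and $v'$ are those below $\gamma w$ and $\gamma w'$ for $\gamma\in\mathcal{R}$. The restriction of $\phi$ to $G_K$ is $\sum_{\gamma\in\Gamma}a_{\gamma\gamma_0}\gamma\varphi_0$. So its residues at $\gamma w$ and $\gamma w'$ are $c_\gamma$ and $-c_\gamma$, where
\[
c_\gamma=\omega(\gamma)^{-1}a_{\gamma\gamma_0},\qquad c_1\neq0 .
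\]
The character $\phi$ is locally trivial above $S'$, and unramified away from $v$ and $v'$.

\step{The reciprocity law}

Let $G=G'\times\F_\ell$ be the admissible quotient cut out by the $\psi_i^{[a]}$ and $\phi$. Let $R[\varepsilon]$ be the ring of dual numbers over $R$, and consider the ring homomorphism
\[
\F[G]\to R[\varepsilon],\qquad(h,c)\mapsto h(1+c\varepsilon).
\]
It sends $\mathbf{z}\Phi_G\mathbf{x}$ to $\varepsilon\Theta$ for some $\Theta\in R$. By Definition~\ref{def:matrix}, \emph{the coefficient of $y_I$ in $\Theta$ is $\delta_I(\varphi)$}.

Push the class in $\cS(\F[G])$ with coordinates $\mathbf{x}$ forward to $M\otimes R[\varepsilon]$. After adjusting by a coboundary, we can represent the result by a cocycle $\tilde{x}+\varepsilon x'$. The cocycle condition reads $dx'=-\phi\cup\tilde{x}$. Therefore
\[
\alpha=x'\cup\tilde{z}-\phi\cup\theta
\]
is a $2$-cocycle with values in $R\otimes\mu_\ell$. We compute its invariant at each place $u$ of $F$.

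\begin{itemize}
\item Suppose that $u$ lies above $S'$. Then $\phi$ is locally trivial, so locally $x'$ is a cocycle and $\alpha=x'\cup\tilde{z}$. If $u\notin Z$, then the class of $x'$ lies in $\mathcal{L}_u(R)$, and the invariant is zero. The invariants at the places of $Z$ add up to $\Theta$, by the construction of $\tilde{z}$.

\item Suppose that $u$ does not lie above $S'\cup\{v,v'\}$. Then all the cochains involved factor locally through the unramified quotient $\widehat{\Z}$, and the invariant is zero.

\item Suppose that $u$ lies above $v$ or $v'$, and let $\sigma$ be its Frobenius element. As $u$ is silent, we have $\tilde{z}=dm$ locally, where $m=(\sigma-1)^{-1}\tilde{z}(\sigma)$. Then
\[
\alpha+d(x'\cup m)=-\phi\cup(\theta+\tilde{x}\cup m).
\]
Here $\theta+\tilde{x}\cup m$ is an unramified local cocycle, whose value at $\sigma$ is
\[
\beta(\sigma):=\theta(\sigma)+\big\langle\tilde{x}(\sigma),\sigma(\sigma-1)^{-1}\tilde{z}(\sigma)\big\rangle .
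\]
The invariant is therefore given by \eqref{eq:tame}.
\end{itemize}

The sum of all the invariants is zero, so
\[
\Theta=\sum_{\gamma\in\mathcal{R}}c_\gamma\,\rho\Big(\beta(\gamma[s,s']g_0\gamma^{-1})-\beta(\gamma g_0\gamma^{-1})\Big).
\]
The restrictions of $\tilde{x}$ and $\tilde{z}$ to $\Delta$ are homomorphisms. For $s_1,s_2\in\Delta$, equation \eqref{eq:theta} thus gives
\[
\beta([s_1,s_2]\sigma)-\beta(\sigma)=\theta([s_1,s_2])
=\langle\tilde{x}(s_2),\tilde{z}(s_1)\rangle-\langle\tilde{x}(s_1),\tilde{z}(s_2)\rangle .
\]
Write $\tilde{x}_\gamma(s)=\tilde{x}(\gamma s\gamma^{-1})$, and use the same notation for $\tilde{z}$, $\bar{x}$, and $\bar{z}$. We have shown that
\begin{equation}\label{eq:Theta}
\Theta=\sum_{\gamma\in\mathcal{R}}c_\gamma\,\rho\Big(\langle\tilde{x}_\gamma(s'),\tilde{z}_\gamma(s)\rangle-\langle\tilde{x}_\gamma(s),\tilde{z}_\gamma(s')\rangle\Big).
\end{equation}

\step{Separating the conjugates}

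For $\gamma\in\mathcal{R}$, define $\kappa_\gamma\in\F_\ell$ by $\gamma^{-1}a=\kappa_\gamma a$ if $\gamma^{-1}a$ is a scalar multiple of $a$, and put $\kappa_\gamma=0$ otherwise. The elements $\gamma^{-1}a$ are distinct, so the non-zero $\kappa_\gamma$ are distinct. We have $\kappa_1=1$. For $s_1,s_2\in\Delta$ and $d\geq1$, put
\[
B_d(s_1,s_2)=\sum_{\gamma\in\mathcal{R}}c_\gamma\kappa_\gamma^d\,\rho\langle\bar{x}_\gamma(s_1),\bar{z}_\gamma(s_2)\rangle\in\F .
\]
By \eqref{eq:nonzero} and the Vandermonde determinant, $B_d(s_0,s')\neq0$ for some $d$ with $\nu\leq d\leq\nu+\ell-2$. We fix this $d$.

Replacing $s_0$ by $gs_0g^{-1}$ multiplies $B_d(s_0,s')$ by $\xi$ and $B_d(s',s_0)$ by $\xi^{-1}$. These two factors are distinct modulo $\varpi$. After making this replacement if necessary, we thus have
\begin{equation}\label{eq:kappa}
\kappa:=(-1)^dB_d(s',s_0)-B_d(s_0,s')\neq0 .
\end{equation}

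Since $d\geq\#\Gamma$, there are linear forms $\lambda_1,\dots,\lambda_d$ on $\F_\ell[\Gamma]$ with $\lambda_j(a)=1$, such that each $\gamma^{-1}a\notin\F_\ell a$ is killed by one of them. Then
\[
\prod_{j=1}^d\lambda_j(\gamma^{-1}a)=\kappa_\gamma^d\qquad\text{for all }\gamma\in\mathcal{R}.
\]

Now let $I=\{i_1,\dots,i_d\}$. By Lemma~\ref{lem:shrink}(1), there are $h_1,\dots,h_d\in\cI$ such that, for all $b\in\F_\ell[\Gamma]$,
\[
(b\psi_{i_j})(h_j)=\lambda_j(b),\qquad(b\psi_i)(h_j)=0\quad\text{for }i\neq i_j .
\]
The group $\cI$ acts trivially on $M$ and on $\mu_\ell$. Hence $\gamma h_j\gamma^{-1}$ acts on $M_R$ as $(1+y_{i_j})^{\lambda_j(\gamma^{-1}a)}$, and on $M_R^*$ as the inverse of this element. We take
\[
s=[h_1,[h_2,\dots,[h_d,s_0]\cdots]]\in\Delta\cap\cI .
\]
For $h\in\cI$ and $s_1\in\Delta$, we have $\tilde{x}_\gamma([h,s_1])=(\gamma h\gamma^{-1}-1)\tilde{x}_\gamma(s_1)$, and likewise for $\tilde{z}$. Consequently,
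\begin{align*}
\tilde{x}_\gamma(s)&\equiv\kappa_\gamma^d\,y_I\,\tilde{x}_\gamma(s_0)&&\pmod{y_I\fa M_R},\\
\tilde{z}_\gamma(s)&\equiv(-1)^d\kappa_\gamma^d\,y_I\,\tilde{z}_\gamma(s_0)&&\pmod{y_I\fa M_R^*}.
\end{align*}
Substituting into \eqref{eq:Theta} gives $\Theta\equiv\kappa y_I\pmod{y_I\fa}$. By \eqref{eq:kappa}, the character $\varphi_I=\varphi$ attached to this $s$ has the required properties.
\end{proof}

\subsection{Diophantine stability}

\begin{proof}[Proof of Proposition~\ref{prop:vanishing}]
We complete the argument begun in Section~\ref{subsec:minimal}. Take $d$ and the characters $\varphi_I$ from Proposition~\ref{prop:symbols}. There are $\binom{n}{d}\geq\binom{n}{\nu}$ of them.

The maps $\varphi\mapsto\Psi(\psi_J+\varphi)$ with $\#J<\nu$ have degree at most $\nu-1$, and they vanish at $0$ by Lemma~\ref{lem:shrink}(2). By \eqref{eq:n} and Lemma~\ref{lem:CW}, they have a common zero $\varphi$ which is a non-empty sum of distinct $\varphi_I$. The observation following \eqref{eq:newton} then gives
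\[
\Psi(\psi_J)=\Psi(\psi_J+\varphi)=0\qquad\text{for all }J\subset\{1,\dots,n\}.
\]
Choose $I$ such that $\varphi_I$ occurs in $\varphi$. Then $\delta_I(\varphi)\neq0$. Consider the element
\[
\mathbf{z}\cdot\Big(\Big(\nabla_\varphi\prod_{i\in I}\nabla_{\psi_i}\Big)\Phi\Big)(0)\cdot\mathbf{x}\ \in\ \Oh/\pi^{2\nu}.
\]
By Lemma~\ref{lem:difference}, it is $\pi^{d+1}$ times a unit. It is also a signed sum of values of $\mathbf{z}\Phi\mathbf{x}$ at characters $\psi_J$ and $\psi_J+\varphi$, so by Lemma~\ref{lem:minimal} it is divisible by $\pi^{2\nu-e}$. This is impossible, because $d+1\leq\nu+\ell-1<2\nu-e$. Hence $\mathrm{rk}(\chi)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:step}]
Choose finite places $v_1,v_2\nmid\ell$ of $k$ with distinct residue characteristics, which split completely in $K(\mu_\ell)$, are of good reduction for $A$, and do not lie below $\Sigma$. Add the places above them to $\Sigma$. For each $j$, prescribe a ramified character at one place above $v_j$ and the trivial character at the others. Let $\chi$ be given by Proposition~\ref{prop:vanishing} for these enlarged data.

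The non-zero characters $\Gal(L/K)\to\F_\ell$ are the $a\chi$ with $a\neq0$, and each of them ramifies above both $v_1$ and $v_2$. So every non-trivial subextension of $L/K$ ramifies above both places. For any prime $p$, the extension $K(\mu_p,A[p^\infty])/K$ is unramified above at least one of them. This proves the linear disjointness.

In the same way, if $P_0\in A(L)$ and $pP_0\in A(K)$, then $K(P_0)/K$ is unramified above $v_1$ or above $v_2$, and so $P_0\in A(K)$. Thus $A(L)/A(K)$ is torsion free. By Kummer theory, each non-trivial eigenspace of $\Gal(L/K)$ on $A(L)\otimes E$ embeds in one of the groups in Proposition~\ref{prop:vanishing}, and so vanishes. Therefore $A(L)=A(K)$.
\end{proof}

\section{Locally algebraically closed towers}\label{sec:tower}

It remains to supply abelian varieties satisfying Definition~\ref{def:condition}, and to apply Theorem~\ref{thm:step} infinitely often.

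\subsection{Twisted powers}

Let $B/k$ be an abelian variety, and let $\eta\colon G_k\to\Z/m\Z$ be a character. The abelian variety $B\otimes_\Z\Z[\zeta_m]$ is a power of $B$. Denote by $B_\eta$ its twist by $\sigma\mapsto\zeta_m^{\eta(\sigma)}$. Thus $T_\ell B_\eta=T_\ell B\otimes\Z[\zeta_m]$, and $\sigma\in G_k$ acts on it as $\sigma\otimes\zeta_m^{\eta(\sigma)}$.

\begin{lemma}\label{lem:twist}
Suppose that $A/k$, which may be zero, satisfies $(\mathrm{C}_\ell)$ over $K$ for every $\ell$. Then for every abelian variety $B/k$, there is a character $\eta$ such that $A\times B_\eta$ satisfies $(\mathrm{C}_\ell)$ over $K$ for every $\ell$.
\end{lemma}

\begin{proof}
Let $m$ be a product of $2\dim B+2$ distinct odd primes. Choose distinct primes $p_1,p_2\equiv1\pmod m$ which are unramified in $K/\Q$, and above which $A$ and $B$ have good reduction. Let $\eta$ be the restriction to $G_k$ of the sum of two characters $G_\Q\to\Z/m\Z$ of order $m$, with conductors $p_1$ and $p_2$.

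Fix $\ell$, and let $I\subset G_k$ be an inertia group above one of the $p_j$ different from $\ell$. Then $I\subset G_{K(\mu_\ell)}$, the group $I$ acts trivially on $T_\ell A$ and $T_\ell B$, and $\eta(I)=\Z/m\Z$.

Let $g_0$ be as in Definition~\ref{def:condition}(1) for $A$. There is a prime $q\mid m$, different from $\ell$, which is not the order of any eigenvalue of $g_0$ on $B[\ell]$. After multiplying $g_0$ by an element of $I$, we may assume that $\eta(g_0)$ has order $q$. The eigenvalues of $g_0$ on $B_\eta[\ell]$ are then the products of its eigenvalues on $B[\ell]$ with the primitive $q$-th roots of unity. None of them is $1$, which gives condition (1).

An element of $I$ whose image under $\eta$ has order $q$ acts on $T_\ell B_\eta$ as a primitive $q$-th root of unity in $\Z[\zeta_m]$. This gives condition (2) for the new factor.
\end{proof}

\subsection{Construction of the field}

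\begin{proof}[Proof of Theorem~\ref{thm:main}]
\leavevmode
\step{The tower}

There are countably many isomorphism classes of abelian varieties $B/k$. There are also countably many pairs $(v,\Lambda_v)$, where $v\notin\Sigma_0$ is a place of $k$ and $\Lambda_v/k_v$ is a finite Galois extension. We list all these objects in a single sequence and treat them in turn.

At each stage we have a finite solvable Galois extension $K/k$ in which $\Sigma_0$ splits completely, and an abelian variety $A/k$ satisfying $(\mathrm{C}_\ell)$ over $K$ for every $\ell$. We begin with $K=k$ and $A=0$.

To treat an abelian variety $B$, we keep $K$ and replace $A$ by the product $A\times B_\eta$ of Lemma~\ref{lem:twist}.

To treat a pair $(v,\Lambda_v)$, choose a place $u\mid v$ of $K$. If $\Lambda_v\subset K_u$, there is nothing to do. Otherwise $\Lambda_vK_u/K_u$ is a non-trivial solvable Galois extension, so it has a cyclic subextension of some prime degree $\ell$. Apply Theorem~\ref{thm:step}, prescribing a character which cuts out this subextension at $u$, and the trivial character at all places above $\Sigma_0$.

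The resulting field $L$ is a solvable Galois extension of $k$ in which $\Sigma_0$ splits completely, and $A(L)=A(K)$. By linear disjointness, $G_{L(\mu_p)}$ and $G_{K(\mu_p)}$ have the same image on $T_pA$ for every prime $p$. So $A$ satisfies every $(\mathrm{C}_p)$ over $L$. We replace $K$ by $L$ and repeat. The degree $[\Lambda_vK_u:K_u]$ decreases each time, so $\Lambda_v\subset K_u$ after finitely many steps.

Let $N$ be the union of all the fields $K$. It is Galois and prosolvable over $k$, and it satisfies condition (1) of the theorem. Once a factor $B_\eta$ has been added to $A$, its group of rational points never grows again. Hence $B_\eta(N)$ is finitely generated, by the Mordell--Weil theorem.

\step{Finite extensions of $N$}

Let $N'/N$ be finite, and let $B/N'$ be an abelian variety. Choose a finite extension $k'/k$ such that $N'=k'N$ and $B$ is defined over $k'$. The Weil restriction $\Res_{k'/k}B$ occurs in our list. Let $\eta$ be the character chosen for it, and let $\eta'$ be its restriction to $G_{k'}$. Then
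\[
(\Res_{k'/k}B)_\eta\cong\Res_{k'/k}(B_{\eta'}),
\]
so $B_{\eta'}(k'\otimes_kN)$ is finitely generated. The algebra $k'\otimes_kN$ is a finite product of fields, one of which is $N'$. Therefore $B_{\eta'}(N')$ is finitely generated. Since $B_{\eta'}$ is a twist of a power of $B$, this proves condition (2).
\end{proof}

\end{document}
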